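\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{assumptions}[Thm]{Assumptions}
\newtheorem{notation}[Thm]{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Mor}{\operatorname{Mor}}

\title[Characterizing quadrics and cones]{Characterizing quadrics and cones among normal varieties with arbitrary singularities}
\author{Claude}
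\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a normal projective variety of dimension $n\geq 3$ with $K_X$ $\QQ$-Cartier. We prove that $-K_X\cdot C>n-1$ for every curve $C\subset X$ if and only if $X$ is a projective space, a quadric, or a cone over the Veronese surface or over a rational normal curve. Nothing else is assumed about the singularities. We also treat pairs, and we describe the extremal rays of length greater than $n-1$ on log canonical pairs. This answers a question of Fujino, Jovinelly, Lehmann and Riedl.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\CC$. Let $X\subset\PP^N$ be a linear space, a normal quadric, or a cone over the Veronese surface or over a rational normal curve. If $X$ has dimension $n$ and degree $d$, then $-K_X$ is $n-1+2/d$ times the hyperplane class. So every curve on $X$ has anticanonical degree greater than $n-1$. We show that for $n\geq3$ no other variety has this property.

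The first result of this kind is due to Cho, Miyaoka and Shepherd-Barron \cite{CMSB} (see also \cite{Ke}), who characterized $\PP^n$ among smooth varieties by the bound $n+1$. Chen and Tseng \cite{CT07} allowed isolated quotients of local complete intersection singularities, and Chen then proved the following.

\begin{Thm}[\cite{Ch}]\label{chen}
A projective variety $X$ of dimension $n\geq3$ with quotient singularities, on which every curve satisfies $-K_X\cdot C\geq n+1$, is isomorphic to $\PP^n$.
\end{Thm}

By a \emph{pair} $(X,\Delta)$ we mean a normal projective variety with an effective $\RR$-divisor such that $K_X+\Delta$ is $\RR$-Cartier. The \emph{length} $l(R)$ of a $(K_X+\Delta)$-negative extremal ray $R$ of a log canonical pair is the least value of $-(K_X+\Delta)\cdot C$ on the rational curves in $R$. Theorem~\ref{chen} was recently strengthened by Fujino, Jovinelly, Lehmann and Riedl, whose result also covers some pairs that are not log canonical.

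\begin{Thm}[{\cite[Corollary 1.2]{FJLR}}]\label{fjlr}
If a log canonical pair $(X,\Delta)$ of dimension $n$ has an extremal ray of length greater than $n$, then $X\cong\PP^n$.
\end{Thm}

The next value, length $n$, is understood for smooth varieties by the theorem of Dedieu and H\"oring \cite{DH}, which completed work of Miyaoka \cite{Mi}, and for toric varieties by \cite{Fu06}. It is asked in \cite[Remark 1.4]{FJLR} whether this classification extends to singular varieties. We extend it, and we cover the whole range above $n-1$. In this range there are infinitely many singular examples with no smooth counterpart.

Write $S(a_1,\dots,a_n)$ for the rational normal scroll, that is, the image of $\PP(\bigoplus\mO_{\PP^1}(a_i))$ under the tautological linear system.

\begin{Thm}\label{main}
Let $(X,\Delta)$ be a pair of dimension $n\geq3$, with arbitrary singularities. Assume that $-(K_X+\Delta)$ is positive on every curve, and that
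$$-(K_X+\Delta)\cdot C>n-1\quad\text{for every rational curve }C\subset X.$$
Then $X$ is isomorphic to one of the following:
\begin{enumerate}
\item $\PP^n$;
\item a normal quadric in $\PP^{n+1}$;
\item the cone $\PP(1,1,1,2,\dots,2)$ over the Veronese surface;
\item the cone $\PP(1,1,d,\dots,d)$ over the rational normal curve of degree $d\geq3$;
\item the scroll $S(0,\dots,0,1,d)$ with $d\geq2$.
\end{enumerate}
The varieties (1)--(4) satisfy the hypothesis with $\Delta=0$. In case (5), $K_X$ is not $\QQ$-Cartier, and the hypothesis holds for a suitable $\Delta$.

If moreover $-(K_X+\Delta)\cdot C\geq n$ for every rational curve, then $X$ is $\PP^n$ or a quadric.
\end{Thm}

For log canonical pairs one extremal ray is enough.

\begin{Thm}\label{rays}
Let $(X,\Delta)$ be a log canonical pair of dimension $n\geq3$, and let $\varphi:X\to Z$ be the contraction of an extremal ray $R$ with $l(R)>n-1$. Then one of the following holds.
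\begin{enumerate}
\item[(a)] $Z$ is a point, and $X$ is in the list of Theorem~\ref{main}.
\item[(b)] $Z$ is a smooth curve, and $\varphi$ is a $\PP^{n-1}$-bundle.
\item[(c)] $\varphi$ is birational. Every irreducible component $E$ of its exceptional locus is a divisor which is contracted to a point and has normalization $\PP^{n-1}$. The coefficient of $E$ in $\Delta$ is at least $l(R)-(n-1)$.
\end{enumerate}
\end{Thm}

Case (c) cannot occur when $\Delta=0$, so we obtain:

\begin{Cor}\label{spectrum}
For $n\geq3$, the lengths greater than $n-1$ of extremal rays of $n$-dimensional projective log canonical varieties are exactly the numbers $n-1+2/d$ with $d=1,2,3,\dots$. A ray of length at least $n$ exists only on $\PP^n$, on quadrics, and on $\PP^{n-1}$-bundles over curves.
\end{Cor}

Here is the plan of the proof. As in \cite{FJLR}, we pass to a terminal model. The essential case is that of a $\QQ$-factorial terminal Fano variety $X$ of Picard number one. The proofs of Theorems~\ref{chen} and~\ref{fjlr} find a rational curve of minimal degree in $X_{reg}$. This is no longer possible, since every line on the Veronese cone meets the vertex. Instead we use the bend and shatter lemma of \cite{JLR} to find an unsplit family of rational curves of dimension at least $2n-4$, with no control on how it meets $X_{sing}$.

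If all its members meet $X_{sing}$, then a general one does so once, at a point where $X$ is transversally a terminal threefold. The deformation theory of twisted curves, in the form used in \cite{CT09,Ch}, then shows that $T_X$ is unstable. The destabilizing foliation exhibits $X$ as a cone.

If a general member lies in $X_{reg}$, we use the main idea of \cite{DH}: a general conic is nowhere tangent to a line, and so the tangent directions of the lines form a quadric. We deduce this from the vector field on the family of conics through two points. That argument is insensitive to the singularities of $X$.

Section 2 collects facts about families of rational curves and produces the large family. Section 3 treats terminal Fano varieties. Section 4 proves Theorems~\ref{main} and~\ref{rays} and ends with some remarks.

\section{Families of rational curves}
\subsection{Unsplit families}
Let $F$ be a normal projective variety. A \emph{family} on $F$ is an irreducible component $\mK$ of $\operatorname{RatCurves}^n(F)$ \cite[II.2]{Ko96}. It carries a $\PP^1$-bundle $U\to\mK$ with a morphism $\ev:U\to F$. All small deformations of a general member of $\mK$ are again members of $\mK$. The family is \emph{unsplit} if it is proper. If $H$ is ample and all rational curves have $H$-degree greater than $c$, then every family of $H$-degree at most $2c$ is unsplit.

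We use Mori's bend and break in the following form \cite[II.5, IV.2]{Ko96}.

\begin{Lem}\label{bb}
Let $\mK$ be an unsplit family and let $m=\dim\ev(U)$.
\begin{enumerate}
\item Let $B$ be the normalization of a component of a fiber of $\ev$. Let $U_B\to B$ be the induced $\PP^1$-bundle and $\sigma$ its tautological section. Then $U_B\setminus\sigma\to F$ is quasi-finite. In particular the fibers of $\ev$ have dimension at most $m-1$.
\item The members meeting a closed set $W$ depend on at most $\dim W+m-1$ parameters.
\item $\dim\mK\leq2m-2$, with equality if and only if any two points of $\ev(U)$ lie on a member.
\end{enumerate}
\end{Lem}

\begin{Thm}[{\cite[Theorems 0.1 and 4.2]{CMSB}}]\label{cmsb}
Let $F$ be a normal projective variety of dimension $m$ with an unsplit family $\mK$ such that any two points of $F$ lie on a member. Then $F\cong\PP^m$, and hence $\mK$ is the family of lines.
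\end{Thm}

\subsection{Existence of large families}
Let $C$ be a smooth projective curve, in any characteristic. The bend and shatter lemma \cite[Lemma 2.1]{JLR} says the following. A $j$-dimensional family of morphisms $C\to F$ with prescribed values at $j$ distinct points has a limit which acquires a nonconstant rational tail at each of these points. The next proposition refines the dimension count made with this lemma in \cite{JLR}.

\begin{Prop}\label{large}
Let $F$ be a normal projective variety of dimension $m$, let $H$ be an ample $\RR$-Cartier divisor, and let $c$ be an integer with $c\leq m<2c$. Assume that every rational curve has $H$-degree greater than $c$, and that $-K_F\cdot C\geq H\cdot C$ for some smooth projective curve $C\subset F_{reg}$. Then $F$ has an unsplit family of $H$-degree at most $2c$ and of dimension at least $2c-2$. In particular, if $c=m$, then $F\cong\PP^m$.
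\end{Prop}

\begin{proof}
The last assertion follows from the first by Lemma~\ref{bb} and Theorem~\ref{cmsb}. Suppose that the first is false. Then the pairs of points which coincide, or which lie on a rational curve of degree at most $2c$, form a subset $\Sigma\subset F\times F$ of dimension less than $2c$. Embed $F$ in a projective space, and let $G$ be the Grassmannian of linear subspaces of codimension $c$. We fix $T,T'\in G$ with $(T\times T')\cap\Sigma=\emptyset$.

Thus there is no nonconstant map $\PP^1\to F$ of degree at most $c$, and no map of degree at most $2c$ which sends $0$ into $T$ and $\infty$ into $T'$. Write $H$ as a positive combination of ample Cartier divisors. The two statements say that certain schemes of finite type are empty, so they survive a general reduction to positive characteristic. From now on we work over an algebraically closed field of positive characteristic. Degrees of curves lie in a discrete set, so there is a number $\ell>c$ with the following properties:
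\begin{itemize}
\item every rational curve has degree at least $\ell$;
\item $F\cap T\cap T'=\emptyset$, and every connected union of rational curves meeting both $T$ and $T'$ has degree at least $2\ell$.
\end{itemize}

Let $g$ be the genus of $C$. Composing with powers of Frobenius, we get components $M\subset\Mor(C,F)$ of arbitrarily large $H$-degree $\delta$ and of dimension $N\geq\delta-mg$. We will prove
\begin{equation}\label{count}
\delta\geq\ell\,(N/c-2).
\end{equation}
This is a contradiction for large $\delta$.

Let $\overline M$ be the closure of the set of graphs in the Hilbert scheme of $C\times F$. For $\Gamma\in\overline M$ and $p\in C$, the support $\Gamma_p\subset F$ of the fiber over $p$ is a point or a connected union of rational curves. The degrees of the $\Gamma_p$ add up to at most $\delta$.

For $u=(p_i,T_i)_{i\leq k}\in(C\times G)^k$ put
$$M_u=\{f\in M: f(p_i)\in T_i\text{ for all }i\}.$$
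Take the largest $k\leq\lfloor N/c\rfloor$ for which $M_u\neq\emptyset$ when $u$ is general, and put $j=\lfloor N/c\rfloor-k$. Then $\dim M_u\geq N-kc\geq jc$. If $j>0$ and $(u,q)$ is general, the maximality of $k$ shows that $\{f(q):f\in M_u\}$ misses a general element of $G$. This set therefore has dimension at most $c-1$. So for general $(u,q_1,\dots,q_j)$, the evaluation map $M_u\to F^j$ has a fiber of dimension at least $j$. Bend and shatter gives $\Gamma\in\overline M$ with
$$\Gamma_{p_i}\cap T_i\neq\emptyset\quad(1\leq i\leq k),\qquad \dim\Gamma_{q_a}=1\quad(1\leq a\leq j).$$

These conditions define a closed subset of $\overline M\times(C\times G)^k\times C^j$. Hence such a $\Gamma$ exists for \emph{every} $(u,q_1,\dots,q_j)$. For $i\leq k/2$ we choose $p_{2i-1}=p_{2i}$, $T_{2i-1}=T$ and $T_{2i}=T'$, and we let no other points coincide. Then $\delta\geq2\ell\lfloor k/2\rfloor+\ell j$, which gives \eqref{count}.
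\end{proof}

\subsection{Projective bundles}
The next lemma and its proof are adapted from H\"oring and Novelli \cite{HN}.

\begin{Lem}\label{bundle}
Let $\pi:P\to V$ be an equidimensional surjective morphism of normal projective varieties, and let $H$ be a $\pi$-ample $\RR$-Cartier divisor. Assume that the general fiber is $\PP^s$, with lines of $H$-degree $\delta$, and that every rational curve in a fiber has $H$-degree greater than $\delta/2$. Then $\pi$ is smooth and all its fibers are isomorphic to $\PP^s$.
\end{Lem}

\begin{proof}
Since $V$ is normal, $\pi$ is universally open, so $P\times_VP$ is irreducible. Hence any two points of a fiber lie on a limit of lines. Such a limit is an integral rational curve of degree $\delta$. It follows that each fiber is irreducible. By Theorem~\ref{cmsb}, the normalization of its support is $\PP^s$, with lines of degree $\delta$.

The support thus has the same degree $\delta^s$ as the general fiber. So the cycle-theoretic fiber has multiplicity one, and the scheme-theoretic fiber is generically reduced \cite[I.6.5]{Ko96}. The normalized fibers all have the same Hilbert polynomial. By \cite[Theorem 12]{Ko11} they are the fibers of a flat family which is finite and birational over $P$. As $P$ is normal, this family is $P$ itself.
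\end{proof}

\subsection{Terminal models}\label{model}
By \cite{BCHM}, every normal projective variety $X$ has a \emph{terminal model}. This is a projective birational morphism $\tau:Y\to X$ such that $Y$ is $\QQ$-factorial and terminal and $K_Y$ is $\tau$-nef. For any pair $(X,\Delta)$, the negativity lemma gives
$$K_Y+\Delta_Y=\tau^*(K_X+\Delta)\quad\text{with }\Delta_Y\geq0.$$
Recall that a terminal variety is smooth in codimension two.

\section{Terminal Fano varieties}
\begin{assumptions}\label{assu}
In this section $X$ is a $\QQ$-factorial terminal Fano variety of dimension $n\geq3$ and Picard number one, and $-K_X\cdot C>n-1$ for every rational curve $C\subset X$.
\end{assumptions}

\begin{Prop}\label{core}
Under Assumptions~\ref{assu}, $X$ is $\PP^n$, a quadric, or $\PP(1,1,1,2,\dots,2)$.
\end{Prop}

This is the combination of Lemmas~\ref{singular} and~\ref{regular} below.

\begin{notation}
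Apply Proposition~\ref{large} with $H=-K_X$ and $c=n-1$. We fix an unsplit family $\mK$ of anticanonical degree $\iota\leq2n-2$ with $\dim\mK\geq2n-4$, and we put $h=-K_X/\iota$. The slope of a torsion-free sheaf $\mathcal G$ on $X$ is defined by $c_1(\mathcal G)\equiv\mu(\mathcal G)\operatorname{rk}(\mathcal G)\,h$. Thus $\mu(T_X)=\iota/n$. Pull-backs of $h$ are also written $h$.
\end{notation}

We need two facts about foliations. First, let $0\neq\mF\subsetneq T_X$ be a saturated subsheaf with
\begin{equation}\label{slopes}
\mu_{\min}(\mF)\geq1\geq\mu_{\max}(T_X/\mF).
\end{equation}
The Lie bracket $\bigwedge^2\mF\to T_X/\mF$ vanishes for slope reasons, and $\mF$ is ample on a general complete intersection curve. So $\mF$ is a foliation with algebraic leaves \cite{BM,KST}. We call the normalization of the closure of a general leaf a \emph{normalized leaf}.

Second, such a foliation has a family of leaves \cite[2.13]{Dr}. This is an equidimensional morphism $\pi:P\to V$ of normal projective varieties, whose general fibers are the normalized leaves, together with a birational morphism $e:P\to X$ which is finite on the fibers of $\pi$. When $\pi$ has reduced fibers, there is an effective $\QQ$-divisor $E$ with
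\begin{equation}\label{leaves}
K_{P/V}+E\sim_\QQ e^*K_\mF.
\end{equation}

\subsection{Foliations by linear spaces}
The following is a numerical variant of the Kobayashi--Ochiai theorem for foliations (compare \cite{AD}). The point is that $h$ is not known to be the class of a Cartier divisor.

\begin{Lem}\label{cone}
Suppose that some $\mF$ satisfying \eqref{slopes} has normalized leaves $\PP^s$, and that $h$ has degree one on their lines. Then the conclusion of Proposition~\ref{core} holds.
\end{Lem}

\begin{proof}
By Lemma~\ref{bundle} with $H=-e^*K_X$, the family of leaves is a smooth $\PP^s$-fibration. We pull it back to a resolution of $V$ and keep the notation. Now $P$ and $V$ are smooth, and \eqref{leaves} gives
$$K_{P/V}+E\equiv-\lambda h,\qquad E\geq0,\quad\lambda\geq s.$$
The variety $V$ is rationally connected, because $X$ is \cite{Zh}.

\smallskip\noindent\emph{Step 1. $E$ is a relative hyperplane.}
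Take a nonconstant map $\PP^1\to V$ through a given point and a general point. The pull-back of $P$ is $P'=\PP(\bigoplus_{i=0}^s\mO(a_i))$ with $0=a_0\leq\dots\leq a_s$. Let $\zeta$ be the tautological class and $\phi$ the class of a fiber. On $P'$ the class $h$ is nef and big, so $h\equiv\zeta+b\phi$ with $b\geq0$. The pull-back $E'$ of $E$ is effective, and
$$E'\equiv(s+1-\lambda)\zeta-\Big(\sum a_i+\lambda b\Big)\phi.$$
The effective cone of $P'$ is spanned by $\phi$ and $\zeta-a_s\phi$. Hence
$$\sum a_i+\lambda b\leq(s+1-\lambda)a_s\leq a_s,$$
so $b=0$ and $a_0=\dots=a_{s-1}=0$. Since $h$ is big, $a_s>0$, and therefore $\lambda=s$.

Thus $E'$ has the class of the relative hyperplane $\PP(\mO^{\oplus s})$. This divisor is exceptional for the birational morphism defined by $\zeta$, so it equals $E'$ by the negativity lemma. We conclude that $E$ is a prime divisor which cuts a hyperplane on every fiber of $\pi$.

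\smallskip\noindent\emph{Step 2. $h$ is the class of a Cartier divisor.}
The bundle $\mE=\pi_*\mO_E(E)$ has rank $s$, and $E=\PP(\mE)$. The divisor $-K_{E/V}\equiv sh|_E$ is nef, so $\mE\otimes\mE^*$ is numerically flat. By \cite[Theorem 1.18]{DPS} it is an iterated extension of unitary flat bundles. Since $V$ is simply connected and $H^1(V,\mO_V)=0$, it is trivial. Its sections then form a matrix algebra, so $\mE$ is a sum of copies of one line bundle and $E\cong\PP^{s-1}\times V$.

The class $h$ is numerically trivial on a section $V_0=\{\mathrm{pt}\}\times V$. The class $h-E$ is a pull-back from $V$, and restricting to $V_0$ gives
$$h\equiv E-\pi^*(E|_{V_0}).$$
The right hand side is a Cartier divisor. Run a minimal model program for $P$ over $X$ \cite{BCHM}. It ends with $X$, since $X$ is $\QQ$-factorial and terminal. Our divisor is trivial on every contracted ray, so it stays Cartier at each step \cite[Theorem 3.7]{KM}. We obtain a Cartier divisor $L\equiv h$ on $X$.

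\smallskip\noindent\emph{Step 3. Identifying $X$.}
This part is classical. We have $-K_X\equiv\iota L$ with $\iota>n-1$. By Kawamata--Viehweg vanishing, $\chi(tL)=0$ for $t=-1,\dots,-(n-1)$ and $\chi(\mO_X)=1$. With $d=L^n$ this gives
$$\chi(tL)=\frac{(t+1)\cdots(t+n-1)(dt+n)}{n!},\qquad h^0(L)=d+n.$$
So $(X,L)$ has $\Delta$-genus zero. By \cite[\S5]{Fuj}, $X$ is $\PP^n$, a quadric, a cone over the Veronese surface, or a rational normal scroll of degree $d\geq3$. A scroll whose class group has rank one is $\PP(1,1,d,\dots,d)$. This is singular in codimension two, so the last case does not occur.
\end{proof}

\subsection{Curves meeting the singular locus}
\begin{Lem}\label{singular}
If every member of $\mK$ meets $X_{sing}$, the conclusion of Proposition~\ref{core} holds.
\end{Lem}

\begin{proof}
\emph{Step 1. A dimension count.}
Let $Z$ be a component of $\ev^{-1}(X_{sing})$ which dominates $\mK$, and let $W=\ev(Z)$. By Lemma~\ref{bb},
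$$2n-4\leq\dim\mK\leq\dim Z\leq\dim W+n-1\leq2n-4.$$
So $\dim\mK=2n-4$, the set $W$ is a component of $X_{sing}$ of dimension $n-3$, and the fibers of $Z\to W$ have dimension $n-1$.

Let $w\in W$ be general, and let $B$ be the normalization of a component of the fiber over $w$. A general point of $B$ gives a general member of $\mK$. The morphism $f:U_B\to X$ is quasi-finite off $\sigma$, hence surjective, and $f^{-1}(X_{sing})\setminus\sigma$ does not dominate $B$. Thus the members of $\mK$ cover $X$, and a general one is parametrized by a map $g:\PP^1\to X$ with $g^{-1}(X_{sing})=\{\infty\}$ and $g(\infty)=w$.

\smallskip\noindent\emph{Step 2. Twisted curves give $\iota<n$.}
Let $\mX\to X$ be the Deligne--Mumford stack of index one covers. It is an isomorphism over $X_{reg}$, and $K_\mX$ is the pull-back of $K_X$. Near $w$ it is $[X^\sharp/\boldsymbol\mu_r]$, where $X^\sharp$ is the index one cover.

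Since $w$ is general in $W$, the intersection of $n-3$ general very ample divisors through $w$ is a terminal threefold germ. Its index one cover is its preimage in $X^\sharp$. By the classification of Mori and Reid (\cite{Mo}, \cite[\S6]{Re}), this preimage is equivariantly a hypersurface in $\CC^4$, possibly a smooth one. In every case of the list, the characters of the four coordinates can be ordered as $\chi_1,\chi_1^{-1},\chi_2,\chi_3$, where $\chi_3$ is also the character of the equation. Hence $X^\sharp$ is a hypersurface in $\CC^{n+1}$, the other $n-3$ coordinates being invariant. The virtual cotangent representation of $\mX$ at $w$ is therefore
\begin{equation}\label{rep}
\chi_1+\chi_1^{-1}+\chi_2+(n-3)\cdot\mathbf 1.
\end{equation}

The map $g$ lifts to a representable morphism $\tilde g:\mC\to\mX$, where $\mC$ is $\PP^1$ with at most one twisted point, at $\infty$ \cite[Lemma 7.2.5]{AV}. The stack $\mX$ is a local complete intersection along the image, and is smooth at the generic point of the image. So the pull-back of its cotangent complex is the sheaf $\tilde g^*\Omega_\mX$. Deformation theory \cite{Ol} and Riemann--Roch on $\mC$ \cite[Theorem 7.2.1]{AGV} give the estimate of \cite{CT09}:
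\begin{align*}
\dim_{[\tilde g]}\Mor(\mC,\mX)&\geq\dim\operatorname{Hom}(\tilde g^*\Omega_\mX,\mO_\mC)-\dim\operatorname{Ext}^1(\tilde g^*\Omega_\mX,\mO_\mC)\\
&=\iota+n-\alpha.
\end{align*}
Here $\alpha$ is the age at $\infty$ of the dual of \eqref{rep}. Two inverse characters together contribute at most $1$ to the age, and one character contributes less than $1$. So $\alpha<2$.

A morphism near $\tilde g$ is determined by the induced map $\PP^1\to X$, which parametrizes a member of $\mK$. If $\infty$ were untwisted, we would have $\alpha=0$ and $\iota+n\leq\dim\mK+3=2n-1$, contrary to $\iota>n-1$. So $\infty$ is twisted, and all nearby morphisms send it into $X_{sing}$. This leaves two parameters for the parametrization. Hence $\iota+n-\alpha\leq\dim\mK+2=2n-2$, and $\iota<n$.

\smallskip\noindent\emph{Step 3. The foliation.}
Let $\mF\subset T_X$ be the part of the Harder--Narasimhan filtration with slopes at least $1$. By Step 2, $\mF\neq T_X$, and we have $\mu_{\max}(T_X/\mF)<1$.

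On $U_B$ we have $T_{U_B/B}\equiv h+\sigma$, because the two sides agree on the fibers and on $\sigma$. Let $C\subset X_{reg}$ be a general complete intersection curve of large degree, and let $C'$ be the normalization of a curve in $f^{-1}(C)$. It misses $\sigma$, so $T_{U_B/B}$ has degree $h\cdot C'$ on it. By the Mehta--Ramanathan theorem, every line subbundle of the pull-back of $T_X/\mF$ to $C'$ has smaller degree. So the map $T_{U_B/B}\to f^*(T_X/\mF)$ vanishes on $C'$.

It follows that a general member of $\mK$ is tangent to $\mF$. In particular $\mF\neq0$, and \eqref{slopes} holds. Let $s$ be the rank of $\mF$, and let $\nu:F\to X$ be a normalized leaf. The leaves depend on $n-s$ parameters. So the general members of $\mK$ lying in $\nu(F)$ give an unsplit covering family $\mK_F$ on $F$ with
$$\dim\mK_F=(2n-4)-(n-s)=n+s-4.$$
By Lemma~\ref{bb}(3), $s\geq n-2$. If $s=n-2$, then $F\cong\PP^s$ and $\mK_F$ is the family of lines, by Theorem~\ref{cmsb}. In that case Lemma~\ref{cone} finishes the proof.

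\smallskip\noindent\emph{Step 4. The rank is not $n-1$.}
Suppose that $s=n-1$, so that $\dim\mK_F=2n-5$. Outside a set of codimension three, $X$ is smooth and the reflexive sheaf $\mF$ has local frames $v_1,\dots,v_{n-1}$. The flows of the $v_i$ lift to $F$, so the $v_i$ lift too. The zeros of $v_1\wedge\dots\wedge v_{n-1}$ define an effective divisor $\Delta_F$ on $F$ with
$$K_F+\Delta_F\sim_\QQ\nu^*K_\mF\equiv-\lambda h,\qquad\lambda\geq n-1.$$
Let $D\subset X$ be the closure of another general leaf. It is an ample $\QQ$-Cartier divisor, and the flows of the $v_i$ preserve it. So the lifts of the $v_i$ are tangent to every component of $\nu^*D$. Therefore $\Delta_F\geq\varepsilon\nu^*D$ for some $\varepsilon>0$.

Let $\tau:Y\to F$ be a terminal model. Applying \S\ref{model} to the pair $(F,\Delta_F-\varepsilon\nu^*D)$, we get
$$-K_Y\equiv\lambda h+\varepsilon\tau^*\nu^*D+\Delta_Y,\qquad\Delta_Y\geq0.$$
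So the strict transform $l$ of a general member of $\mK_F$ has $-K_Y\cdot l>n-1$. By Lemma~\ref{bb}(2), the members meeting $\tau(Y_{sing})$ depend on at most $(n-4)+(n-2)=2n-6$ parameters. Hence $l\subset Y_{reg}$ and $-K_Y\cdot l\geq n$. But then $l$ moves in a family of dimension at least $n+(n-1)-3=2n-4$, a contradiction.
\end{proof}

\subsection{Curves in the smooth locus}
\begin{Lem}\label{regular}
If a general member of $\mK$ lies in $X_{reg}$, the conclusion of Proposition~\ref{core} holds.
\end{Lem}

\begin{proof}
We may assume that $X\not\cong\PP^n$. Call a rational curve \emph{short} if its anticanonical degree is at most $2n-2$. By Theorem~\ref{cmsb}, no short curve joins two general points.

Now $\iota$ is an integer, so $\iota\geq n$, and $\dim\mK\geq\iota+n-3$. By Lemma~\ref{bb}(3), we have $\iota=n$ and $\dim\mK=2n-3$, and the members of $\mK$ cover $X$. By \cite[II.3.10, IV.2.9]{Ko96}, there is a dense open set $\mK^\circ\subset\mK$ of curves $g:\PP^1\to X_{reg}$ with
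\begin{equation}\label{standard}
g^*T_X\cong\mO(2)\oplus\mO(1)^{\oplus n-2}\oplus\mO.
\end{equation}
The first summand is $T_{\PP^1}$. We will often use that a general deformation of a free curve avoids a given subset of codimension two \cite[II.3.7]{Ko96}.

Let $\mV$ be the closure, in the bundle of tangent directions of $X_{reg}$, of the set of tangent directions to members of $\mK^\circ$. By \eqref{standard}, a section of the normal bundle of $g$ with a double zero vanishes. So $\mV$ has dimension $2n-2$, and it is a prime divisor. It is defined by a section
$$q\in H^0(X_{reg},S^d\Omega_X\otimes N),$$
where $d\geq1$ and $N$ is a line bundle. The zero set of $q$ in $X_{reg}$ has codimension at least two.

\smallskip\noindent\emph{Step 1. Conics through two points.}
The members of $\mK^\circ$ through a general point sweep out a dense subset of a divisor. This divisor is ample, so a general member of $\mK^\circ$ meets that subset. Hence two general points are joined by a chain of two members of $\mK^\circ$. Such a chain can be smoothed to a free curve. So the space of two-pointed stable maps of genus zero and anticanonical degree $2n$ has a component which dominates $X\times X$ and whose general point is a free curve in $X_{reg}$. This component has dimension $3n-1$. Let $M$ be a reduced irreducible component of its fiber over a general point $(x_1,x_2)$. Then $\dim M=n-1$.

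Since $2n\leq3(n-1)$, the image cycle of a map in $M$ has at most two components, counted with multiplicity. If it has two, then each has degree less than $n+1$ and is short, so neither contains both $x_1$ and $x_2$. The source has no contracted component. Indeed, by stability a maximal contracted subtree would carry a marking and meet two noncontracted components, and one of these would then pass through both points. So the source is either $\PP^1$, or two copies of $\PP^1$ with one marking on each, and the map is birational onto its image.

In particular these maps have no automorphisms. So $M$ is a projective variety with a universal curve $\pi:S\to M$, sections $\sigma_1,\sigma_2$, and a morphism $f:S\to X$. The line bundle $\omega_\pi(\sigma_1+\sigma_2)$ is trivial on every fiber and on $\sigma_1$, hence trivial. We obtain a global vector field on $S$,
$$\xi:\Omega_S\longrightarrow\omega_\pi(\sigma_1+\sigma_2)\cong\mO_S.$$
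On a smooth fiber with markings $0$ and $\infty$ it is $t\,\partial/\partial t$.

The union of the short curves through $x_1$ is closed and misses $x_2$, and vice versa. Since $S$ is irreducible, a general point $x_3\in f(S)$ lies in neither union. A curve in $f^{-1}(x_3)$ would give a complete one-dimensional family of integral rational curves through $x_1$ and $x_2$, which bend and break forbids. So $f$ is generically finite, and it is dominant because $\dim S=n$.

Let $\gamma:\PP^1\to X_{reg}$ be a general fiber of $\pi$. By generic smoothness of $f$, the sections of $\gamma^*T_X$ vanishing at $0$ and $\infty$ generate this bundle at a general point. Its degree is $2n$, so
\begin{equation}\label{conic}
\gamma^*T_X\cong\mO(2)^{\oplus n}.
\end{equation}
It follows that $f$ is \'etale along $\PP^1\setminus\{0,\infty\}$. It also follows that $T_X$ is semistable of slope $1$.

\smallskip\noindent\emph{Step 2. The vector field preserves $\mV$.}
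Let $z\in S$ be a point where $f$ is \'etale, with $f(z)\in X_{reg}$. We regard $\xi$ as a holomorphic vector field on a small neighborhood of $f(z)$. We claim that its flow preserves $\mV$.

Let $g$ be a member of $\mK^\circ$ with $g(0)=f(z)$, and let $\theta\in H^0(g^*\Omega_X)$ be the projection onto the last summand in \eqref{standard}. The component $\Gamma$ of $\PP^1\times_XS$ through $(0,z)$ is a projective curve. The function $\theta(\xi)$ is regular on $\Gamma$, hence constant. So the local section $g^*\xi$ of \eqref{standard} has constant last component. The other summands have positive degree, so $g^*\xi$ agrees to first order at $0$ with a global section of $g^*T_X$.

As $g$ is free, this global section is tangent to a deformation $g_u$ of $g$. The path $u\mapsto[g_u'(0)]$ lies in $\mV$. Its velocity at $u=0$ is the value at $[g'(0)]$ of the natural lift of $\xi$ to the bundle of tangent directions. Letting $z$ and $g$ vary, we see that this lift is tangent to $\mV$ along a dense subset. This proves the claim.

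\smallskip\noindent\emph{Step 3. The form $q$ is quadratic.}
Evaluating $q$ on the tangent vectors of $\gamma$ gives a section $q(\gamma')$ of $\gamma^*N\otimes\omega_{\PP^1}^{\otimes d}$. By \eqref{conic}, deformations of $\gamma$ move its first order jet at a point in all directions. Since $\gamma$ is a general two-pointed curve, $q(\gamma')$ is nonzero at $0$ and at $\infty$. The flow of $\xi$ preserves both $\xi$ and $\mV$. So the zero set of $q(\gamma')$ in $\PP^1\setminus\{0,\infty\}$ is open, hence empty. Therefore $\deg\gamma^*N=2d$, that is, $N\equiv dh$.

Now restrict $q$ to a general member $g$ of $\mK^\circ$. Let $a$, $b=(b_1,\dots,b_{n-2})$ and $c$ be fiber coordinates on the summands of \eqref{standard}. Since $g^*N\cong\mO(d)$, the coefficient of $a^ib^Jc^k$ in $g^*q$ is a section of
$$\mO(d-2i-|J|)=\mO(k-i).$$
At a general point $x$ of the curve, the tangent direction $[1:0:0]$ is a general point of $\mV$. So it is a smooth point of the hypersurface $q_x=0$. The tangent hyperplane there is $c=0$, because the deformations of $g$ fixing $x$ move the tangent direction along all the $b_j$. Hence the monomials $a^d$ and $a^{d-1}b_j$ do not occur in $g^*q$, while $a^{d-1}c$ does. This forces $d\leq2$.

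If $d=1$, then $g^*q=\alpha c$ with $\alpha\in H^0(\mO(1))$. This is impossible, since $g$ avoids the zero set of $q$. So $d=2$ and
\begin{equation}\label{form}
g^*q=\alpha\,ac+Q(b)+c\,\beta(b)+\delta c^2.
\end{equation}
Here $\alpha$ is a nonzero constant, $Q$ is a quadratic form with constant coefficients, and $\beta$ is linear in $b$. Let $s$ be the corank of $Q$. The radical of \eqref{form} is given by
$$c=0,\qquad b\in\ker Q,\qquad \alpha a+\beta(b)=0.$$
It is a subbundle isomorphic to $\mO(1)^{\oplus s}$, and it meets $T_{\PP^1}$ trivially at every point.

\smallskip\noindent\emph{Step 4. The case $s>0$.}
Let $\mF\subset T_X$ be the saturated subsheaf defined by the radical of $q$. It is a subbundle along $g$, and $g^*\mF\cong\mO(1)^{\oplus s}$. So $\mu(\mF)=1$. Since $T_X$ is semistable of slope $1$, condition \eqref{slopes} holds.

Let $\overline G$ be the closure of the union of the leaves through general points of $g(\PP^1)$, and let $G$ be its normalization. It has dimension $s+1$. The curve $g$ is nowhere tangent to $\mF$. So for each $t\in\PP^1$, the local leaves through the points $g(t')$ with $t'$ near $t$ form a smooth analytic branch of $\overline G$. Hence $g$ lifts to $G_{reg}$, and $T_G$ restricts to $\mO(2)\oplus\mO(1)^{\oplus s}$ on the lift. The lift therefore belongs to an unsplit family of dimension $2s$. By Lemma~\ref{bb} and Theorem~\ref{cmsb}, $G\cong\PP^{s+1}$ and the lift is a line.

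The codimension one foliation induced on $G$ is regular along this line and everywhere transverse to it. So it is defined by an integrable section of $\Omega_{\PP^{s+1}}(2)$. Such a section is $y_0\,dy_1-y_1\,dy_0$ in suitable coordinates, so the foliation is a pencil of hyperplanes. Thus the normalized leaves of $\mF$ are isomorphic to $\PP^s$, and $h$ has degree one on their lines. Lemma~\ref{cone} applies.

\smallskip\noindent\emph{Step 5. The case $s=0$.}
The discriminant of $q$ is a nonzero section of $2K_X+nN\equiv0$, so it has no zeros. Thus $q$ is a holomorphic conformal structure on $X_{reg}$. We show that it is flat by restricting the curvature to rational curves, an idea of Ye \cite{Ye}. The Weyl tensor is a section of $T_X\otimes\Omega_X^{\otimes3}$, and for $n=3$ the Cotton tensor is a section of $\Omega_X^{\otimes3}$. Both vanish by \eqref{conic}. So the structure is locally isomorphic to that of the smooth quadric $Q^n$. By Liouville's theorem, its local conformal vector fields form a local system of Lie algebras with stalk $\mathfrak{so}_{n+2}$.

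The group $\pi_1(X_{reg})$ is finite \cite{Br}. Let $X'\to X$ be the finite Galois cover, with $X'$ normal, which extends the universal cover of $X_{reg}$. The local system becomes trivial on this cover. Vector fields extend in codimension two, so $\mathfrak{so}_{n+2}\subset H^0(X',T_{X'})$. Since $X'$ is Fano, its automorphism group is linear algebraic, and we get an action of $\operatorname{Spin}_{n+2}$ on $X'$. The isotropy algebra of a general point is the parabolic subalgebra corresponding to $Q^n$. The orbit of this point is therefore isomorphic to $Q^n$, and so $X'\cong Q^n$.

It remains to show that the Galois group is trivial. Represent a nontrivial element by an orthogonal matrix $A$ of finite order, with eigenspaces $V_\lambda\subset\CC^{n+2}$. We claim that $A$ has two orthogonal isotropic eigenvectors $v,v'$ with different eigenvalues.

If the only eigenvalues are $\pm1$, then $V_1$ and $V_{-1}$ both have dimension at least two, because $A$ fixes no divisor of $Q^n$. We take an isotropic vector in each. Otherwise take $v\in V_\lambda$ with $\lambda\neq\pm1$, and note that $V_\lambda$ and $V_{1/\lambda}$ are isotropic and dual to each other. If $\dim V_{1/\lambda}\geq2$, take $v'\in V_{1/\lambda}\cap v^\perp$. If not, $(V_\lambda\oplus V_{1/\lambda})^\perp$ has dimension $n\geq3$. On this space $A$ has an eigenvalue other than $\pm1$ or a multiple eigenvalue, and in both cases it has an isotropic eigenvector $v'$. This proves the claim.

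The vectors $v,v'$ span a line in $Q^n$ which $A$ preserves and on which it acts nontrivially. The image of this line in $X$ is a rational curve of anticanonical degree at most $n/2$. This contradicts Assumptions~\ref{assu}. Hence $X\cong Q^n$.
\end{proof}

\section{Proofs of the theorems and some remarks}
We first treat the contractions whose target is not a point.

\begin{Prop}\label{contr}
In the situation of Theorem~\ref{rays}, if $Z$ is not a point, then (b) or (c) holds.
\end{Prop}

\begin{proof}
Put $H=-(K_X+\Delta)$. By \cite[Corollary 2.3]{FJLR}, every positive-dimensional component $E$ of a fiber of $\varphi$ satisfies $l(R)\leq\dim E+1$. So all such components have dimension $n-1$.

\smallskip\noindent\emph{Case I. $\varphi$ is not birational.}
Then $Z$ is a smooth curve. A general fiber $F$ is normal, and $-K_F\cdot C\geq H\cdot C$ for a general complete intersection curve $C\subset F$. Proposition~\ref{large} with $c=n-1$ gives $F\cong\PP^{n-1}$, with lines of degree at most $2n-2$. By Lemma~\ref{bundle} and Tsen's theorem, $X=\PP(\mE)$ for a vector bundle $\mE$ on $Z$.

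\smallskip\noindent\emph{Case II. $\varphi$ is birational.}
Each component $E$ of the exceptional locus is a divisor contracted to a point. Let $F$ be its normalization and $b\leq1$ its coefficient in $\Delta$. Let $\tau:Y\to X$ be a terminal model and $E_Y$ the strict transform of $E$. There is an open set $F^\circ\subset F_{reg}$, with complement of codimension at least two, which is also open in the normalization of $E_Y$ and maps into $Y_{reg}$.

Let $C\subset F^\circ$ be a projective curve through a general point. Then $K_F\cdot C\leq(K_Y+E_Y)\cdot C$ by adjunction, and $(\Delta_Y-bE_Y)\cdot C\geq0$. Hence
\begin{equation}\label{adj}
H\cdot C\leq-K_F\cdot C+(1-b)\,E_Y\cdot C.
\end{equation}
First let $C$ be cut out by $n-2$ general very ample divisors of $X$. They cut out a surface in $Y$ on which $E_Y$ is an exceptional curve, so $E_Y\cdot C<0$. By \eqref{adj} and Proposition~\ref{large}, $F\cong\PP^{n-1}$. Thus $\operatorname{Pic}F^\circ=\mathbb Z$, and $E_Y$ has negative degree there. Now let $C$ be a general line. Then $E_Y\cdot C\leq-1$, and \eqref{adj} gives $l(R)\leq n-1+b$.
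\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\tau:Y\to X$ be a terminal model. The divisor
$$H=-\tau^*(K_X+\Delta)=-(K_Y+\Delta_Y)$$
is nef, and it vanishes only on the curves contracted by $\tau$.

\smallskip\noindent\emph{Step 1. A long extremal ray.}
There is a $K_Y$-negative extremal ray $R$ with $\Delta_Y\cdot R\geq0$. If $\Delta_Y=0$, any $K_Y$-negative ray will do. Otherwise $\Delta_Y$ is positive on some extremal ray, and $K_Y=-H-\Delta_Y$ is negative on that ray.

Since $K_Y$ is $\tau$-nef, no curve in $R$ is contracted by $\tau$. So every rational curve $C$ in $R$ has $-K_Y\cdot C\geq H\cdot C>n-1$. If $Y$ has Picard number one, then $Y=X$ satisfies Assumptions~\ref{assu}, and Proposition~\ref{core} applies. Otherwise Proposition~\ref{contr}, applied to $(Y,0)$, shows that $Y=\PP(\mE)$ over a smooth curve, say of genus $g$.

\smallskip\noindent\emph{Step 2. Projective bundles.}
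Let $\phi$ be the class of a fiber, and let $\zeta$ be the nef, non-ample class which has degree one on the lines in the fibers. List the Harder--Narasimhan slopes of $\mE$ with multiplicities and subtract the smallest, to get $0=a_1\leq\dots\leq a_n$. Then
$$\zeta^n=\sum a_i,\qquad -K_Y\equiv n\zeta+\Big(2-2g-\sum a_i\Big)\phi,$$
and the pseudoeffective cone is spanned by $\phi$ and $\zeta-a_n\phi$ \cite[IV.3]{Na}. Write $H\equiv(n-t)\zeta+\beta\phi$. We have $\beta\geq0$, and intersecting with a general line in a fiber gives $0\leq t<1$. Since $\Delta_Y$ is effective,
\begin{equation}\label{scroll}
\beta+a_1+\dots+a_{n-1}+(1-t)a_n\leq2-2g.
\end{equation}
In particular $g\leq1$.

Suppose that $g=1$. Then $\beta=0$ and $\mE$ is semistable. By Atiyah's classification, $\mE$ has a quotient line bundle of the same slope after an \'etale base change. So some curve $C\subset Y$ has $\zeta\cdot C=H\cdot C=0$, and $\tau$ contracts it. Then ample divisors on $X$ pull back to multiples of $\zeta$. This contradicts $\zeta^n=0$.

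So $g=0$ and $Y=\PP(\bigoplus\mO(a_i))$. A section $C$ with $\zeta\cdot C=0$ is a rational curve with $H\cdot C=\beta\leq2\leq n-1$, so $\tau$ contracts it. Therefore $a_n>0$ and $X=S(a_1,\dots,a_n)$. By \eqref{scroll}, $a_1+\dots+a_{n-1}\leq1$. Put $d=a_n$. If the sum is $0$, then $X=\PP(1,1,d,\dots,d)$, which is in case (1), (2) or (4). If the sum is $1$, then $X=S(0,\dots,0,1,d)$. This is a quadric for $d=1$, and is in case (5) for $d\geq2$.

\smallskip\noindent\emph{Step 3. The remaining assertions.}
In cases (1)--(4), the least anticanonical degree of a curve is $n+1$, $n$, $n-\frac12$ and $n-1+\frac2d$ respectively. In case (5) the morphism $\tau$ is small and $K_Y\cdot C=d-1\neq0$, so $K_X$ is not $\QQ$-Cartier. If $D\in|\zeta-d\phi|$, then
$$-\Big(K_Y+\big(1-\tfrac1d\big)D\Big)\sim_\QQ\big(n-1+\tfrac1d\big)\zeta.$$
So the hypothesis holds for $\Delta=(1-\frac1d)\tau_*D$.

Finally, in cases (3) and (4) every effective divisor is nef, so lines have $-(K_X+\Delta)$-degree less than $n$. In case (5), \eqref{scroll} forces $t>0$, so the lines in the fibers have degree $n-t<n$. This proves the last statement.
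\end{proof}

\begin{proof}[Proof of Theorem~\ref{rays}]
By Proposition~\ref{contr} we may assume that $Z$ is a point. Then $-(K_X+\Delta)$ is ample and every curve lies in $R$, so Theorem~\ref{main} applies.
\end{proof}

\begin{Rem}
The bound $n-1$ is optimal. A smooth cubic hypersurface satisfies $-K_X\cdot C\geq n-1$ for all curves and is not in the list. The bound in (c) is also optimal: if $E$ is the exceptional divisor of the blow-up of a smooth point and $\Delta=bE$ with $0\leq b\leq1$, the corresponding ray has length $n-1+b$. We do not classify the varieties whose least degree is exactly $n-1$.
\end{Rem}

\begin{Rem}
Fujino and Ishitsuka \cite{FI} conjectured that the lengths of $n$-dimensional $\QQ$-factorial log canonical Fano varieties of Picard number one satisfy the ascending chain condition. Corollary~\ref{spectrum} proves this for lengths greater than $n-1$, and shows that $n-1$ is the largest accumulation point of the set of lengths.
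\end{Rem}

\begin{thebibliography}{BCHM10}
\bibitem[AGV08]{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem[AV02]{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem[AD14]{AD} C. Araujo and S. Druel, \emph{On codimension 1 del Pezzo foliations on varieties with mild singularities}, Math. Ann. 360 (2014).
\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BM16]{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation theory in algebraic geometry, Springer, 2016.
\bibitem[Br21]{Br} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).
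\bibitem[Ch06]{Ch} J.-C. Chen, \emph{Characterizing projective spaces for varieties with at most quotient singularities}, arXiv preprint, 2006; Bull. Inst. Math. Acad. Sin. (N.S.) 12 (2017).
\bibitem[CT07]{CT07} J.-C. Chen and H.-H. Tseng, \emph{Note on characterization of projective spaces}, Comm. Algebra 35 (2007).
\bibitem[CT09]{CT09} J.-C. Chen and H.-H. Tseng, \emph{Cone theorem via Deligne--Mumford stacks}, Math. Ann. 345 (2009).
\bibitem[CMSB02]{CMSB} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).
\bibitem[DH17]{DH} T. Dedieu and A. H\"oring, \emph{Numerical characterisation of quadrics}, Algebr. Geom. 4 (2017).
\bibitem[DPS94]{DPS} J.-P. Demailly, T. Peternell and M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).
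\bibitem[Dr17]{Dr} S. Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. 369 (2017), arXiv:1507.01348.
\bibitem[Fu06]{Fu06} O. Fujino, \emph{Toric varieties whose canonical divisors are divisible by their dimensions}, Osaka J. Math. 43 (2006).
\bibitem[FI13]{FI} O. Fujino and Y. Ishitsuka, \emph{On the ACC for lengths of extremal rays}, Tohoku Math. J. 65 (2013).
\bibitem[FJLR26]{FJLR} O. Fujino, E. Jovinelly, B. Lehmann and E. Riedl, \emph{A characterization of projective space via lengths of extremal rays}, arXiv:2602.22192.
\bibitem[Fuj90]{Fuj} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.
\bibitem[HN13]{HN} A. H\"oring and C. Novelli, \emph{Mori contractions of maximal length}, Publ. Res. Inst. Math. Sci. 49 (2013).
\bibitem[JLR25]{JLR} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, arXiv:2509.08065.
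\bibitem[Ke02]{Ke} S. Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka, Mori and Shepherd-Barron}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.
\bibitem[KST07]{KST} S. Kebekus, L. Sol\'a Conde and M. Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007).
\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ko11]{Ko11} J. Koll\'ar, \emph{Simultaneous normalization and algebra husks}, Asian J. Math. 15 (2011).
\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Mi04]{Mi} Y. Miyaoka, \emph{Numerical characterisations of hyperquadrics}, Adv. Stud. Pure Math. 42 (2004).
\bibitem[Mo85]{Mo} S. Mori, \emph{On 3-dimensional terminal singularities}, Nagoya Math. J. 98 (1985).
\bibitem[Na04]{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
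\bibitem[Ol06]{Ol} M. Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. 253 (2006).
\bibitem[Re87]{Re} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[Ye94]{Ye} Y.-G. Ye, \emph{Extremal rays and null geodesics on a complex conformal manifold}, Internat. J. Math. 5 (1994).
\bibitem[Zh06]{Zh} Q. Zhang, \emph{Rational connectedness of log $\QQ$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
\end{thebibliography}
\end{document}
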